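# Strict Menus and Black-Box Reductions in Mechanism Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the valuation classes for which Bayesian incentive compatible mechanism design reduces efficiently to algorithm design for welfare. The governing quantity is $M(\epsilon)$, the size of the largest menu of priced lotteries in which every option is some type's favorite by a margin of $\epsilon$. We give an exactly incentive compatible reduction that loses $O(\epsilon)$ per agent and uses $\tilde O(M(\epsilon)/\epsilon^6)$ samples and calls to the algorithm. This count holds in every execution and does not depend on the number of agents. Conversely, for every class, a reduction with sample access to the prior and loss $\mathrm{poly}(\epsilon)$ needs $\mathrm{poly}(\epsilon)M(\epsilon)$ samples and calls. For valuations convex in $d$ parameters, the optimal cost is $\epsilon^{-d/2-O(1)}$, roughly the square root of the number of points needed to cover the type space.

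## 1 Introduction

We answer two questions of Dughmi, Hartline, Kleinberg and Niazadeh (2021) with one characterization: *welfare maximization has an efficient, exactly incentive compatible black-box reduction from samples if and only if the valuation class has no large strict menu.*

Dughmi et al. convert any algorithm for $n$ agents into an exactly Bayesian incentive compatible (BIC) mechanism that loses $O(\epsilon)$ welfare per agent. The expected running time is polynomial in $n$ and $\epsilon^{-\Delta}$, where $\Delta$ is the doubling dimension of the type spaces. Their stated bounds multiply out to $\tilde O(n\epsilon^{-8\Delta-14})$ calls to the algorithm. They ask whether the exponential dependence on $\Delta$ is necessary, and whether a milder measure of the type space can replace it.

**Strict menus.** Write $t\cdot x\in[0,1]$ for the expected value of type $t$ for a lottery $x$ over outcomes. An *$\epsilon$-strict menu* of size $M$ consists of types $t_k$, lotteries $x_k$ and prices $p_k$, for $k\in[M]$, such that
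$$t_k\cdot x_k-p_k\ \ge\ t_k\cdot x_l-p_l+\epsilon\qquad\text{for all }k\ne l. \tag{1}$$
For a class $\mathcal V$ of valuations, let $M_{\mathcal V}(\epsilon)$ be the supremum of these sizes. The *cost* of a reduction is the number of type profiles it samples plus the number of calls it makes to the algorithm.

**Theorem 1.1.** *Suppose each agent's valuation class satisfies $M_{\mathcal V}(\epsilon)\le M$. There is an exactly BIC reduction with loss $O(\epsilon)$ per agent whose cost is $\tilde O(M/\epsilon^6)$ in every execution, for any number of agents. Its expected running time is $\mathrm{poly}(n,M,1/\epsilon)$.*

The reduction needs no knowledge of the class except the bound $M$. All its calls but the last are made without looking at the reports. The converse holds for each class separately.

**Theorem 1.2.** *There are absolute constants $c,C>0$ with the following property. If $\mathcal V$ has an $\epsilon$-strict menu of size $M$, then in environments with $O(\epsilon^{-C}\log 2M)$ agents whose valuations lie in $\mathcal V$:*

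*(a) every BIC reduction with sample access to the prior and loss at most $c\epsilon^6$ has expected cost at least $c\epsilon^{10}M$ on some instance;*

*(b) even if the prior is known, every BIC reduction with loss at most $c\epsilon^9$ makes at least $c\epsilon^CM^{c\epsilon^3}$ calls in expectation on some instance.*

Section 5.1 specifies the model for these bounds. Here are three examples, with constants depending on $\Delta$ and $d$. The last column refers to the worst class of the given kind.

| Valuations | Bound on $M(\epsilon)$ | Our cost | Necessary cost |
|---|---|---|---|
| Doubling dimension $\Delta\ge2$ (integer) | $(2/\epsilon)^\Delta$ | $\tilde O(\epsilon^{-\Delta-4})$ | $\Omega(\epsilon^{-\Delta})$ |
| Convex and Lipschitz in $d\ge4$ parameters | $(1+\sqrt{2/\epsilon})^d$ | $\tilde O(\epsilon^{-d/2-4})$ | $\Omega(\epsilon^{-d/2})$ |
| Private value and deadline | $(1+2/\epsilon)^2$ | $\tilde O(\epsilon^{-6})$ | |

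The second row includes additive and unit-demand bidders, whose covering number has order $\epsilon^{-d}$. In the third row the doubling dimension and the covering numbers are infinite, so bounds in those terms say nothing.

**Black-box reductions and related work.** Hartline and Lucier (2010) gave the first Bayesian reduction, for single-dimensional agents. Hartline, Kleinberg and Malekian (2015) and Bei and Huang (2011) treated multi-dimensional agents. We keep the replicas and surrogates of the former. From Dughmi et al. we take the multiple-urns problem, exponential weights, and online prices in the style of Agrawal and Devanur (2015). Cai et al. (2021) extend that machinery to revenue. Gergatsouli, Lucier and Tzamos (2019) proved an exponential lower bound for one class, the additive buyer. Like theirs, our lower bounds rest on cyclic monotonicity.

Our welfare analysis controls dual potentials instead of distances between types. In empirical optimal transport, the same idea halves the dimension exponent (Manole and Niles-Weed 2021; Hundrieser, Staudt and Munk 2022). We also reserve a small probability for a correction by a linear Bernoulli factory, a device that Paes Leme and Niazadeh (2026) use for exact rounding.

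**Organization.** Section 2 develops strict menus. Section 3 solves the multiple-urns problem with a fixed number of samples. Section 4 gives the reduction and Section 5 the lower bounds.

## 2 Basics of Strict Menus

Agent $i$ has a type drawn independently from $F_i$. A type $t$ has value $v(t,o)\in[0,1]$ for outcome $o$, and we extend $t\cdot x$ linearly in both arguments. A reduction can sample profiles, evaluate $v$, and call a possibly randomized algorithm $\mathcal A$. Let $\mathrm{val}_i(\mathcal A)$ be agent $i$'s expected value under $\mathcal A$.

Arithmetic, exponentials, logarithms and coins of known bias take unit time. We assume measurability throughout, and $\epsilon\in(0,1]$.

**Proposition 2.1.**

*(a) If $\mathcal V$ has doubling dimension $\Delta$ in the supremum norm, then $M_{\mathcal V}(\epsilon)\le(2/\epsilon)^\Delta$.*

*(b) If types are points $\theta$ of the unit ball of $\mathbb R^d$, and each $v(\cdot,o)$ is convex and $1$-Lipschitz, then $M_{\mathcal V}(\epsilon)\le(1+\sqrt{2/\epsilon})^d$.*

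*(c) For the valuations $o\mapsto b\,\mathbf 1[o\le\tau]$, with $b\in[0,1]$ and $o,\tau\in\mathbb R$, we have $M_{\mathcal V}(\epsilon)\le(1+2/\epsilon)^2$.*

*Proof.* Adding (1) for $(k,l)$ and for $(l,k)$ gives $(t_k-t_l)\cdot(x_k-x_l)\ge2\epsilon$.

(a) The types are therefore at pairwise distance at least $\epsilon$. Halving diameters $\lfloor\log_2(1/\epsilon)\rfloor+1$ times puts them in different parts.

(b) Let $y_k$ be a subgradient, of norm at most $1$, of $\theta\mapsto\mathbb E_{o\sim x_k}v(\theta,o)$ at $\theta_k$. Convexity gives $\langle\theta_k-\theta_l,y_k-y_l\rangle\ge2\epsilon$. As in Minty's parametrization of monotone sets, consider the points $\theta_k+y_k$. They lie in the ball of radius $2$. Their squared distances are at least $8\epsilon$, because $|a+b|^2\ge4\langle a,b\rangle$. Comparing volumes gives the bound.

(c) Group the types by $b$ into intervals of length $\epsilon/2$, and put $u_k=t_k\cdot x_k-p_k$. By (1), these utilities differ by at most $1$. Within a group, $\tau_k\le\tau_l$ implies $t_l\ge t_k-\epsilon/2$ pointwise, so (1) gives $u_l\ge u_k+\epsilon/2$. Each group thus has at most $1+2/\epsilon$ members. ∎

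Let $\mathcal U$ be the class of *indirect utilities* $u(t)=\max_j(t\cdot x_j-p_j)$ of finite menus with smallest price $0$. These take values in $[0,1]$. For independent $s^1,\dots,s^m\sim F$, define
$$\Gamma_m(F)=\mathbb E\sup_{u\in\mathcal U}\Big(\frac1m\sum_{j}u(s^j)-\mathbb E_{t\sim F}\,u(t)\Big).$$
Shifting all prices by a constant leaves the bracket unchanged.

**Lemma 2.2.** *For every prior $F$ with valuations in $\mathcal V$,*
$$\Gamma_m(F)=O\Big(\epsilon+\frac1{\sqrt m}\int_\epsilon^1\sqrt{M_{\mathcal V}(z)\ln(2/z)}\,dz\Big).$$

*Proof.* Say that $\mathcal U$ *$z$-shatters* $t_1,\dots,t_N$ if there are levels $h_k$ with the following property. For each $S\subseteq[N]$, some $u\in\mathcal U$ has $u(t_k)\ge h_k+z$ on $S$ and $u(t_k)\le h_k$ off $S$.

Take $S=\{k\}$ and let $(x_k,p_k)$ be the option attaining $u(t_k)$. It gives $t_k$ utility at least $h_k+z$, and every other $t_l$ at most $h_l$. These options form a $z$-strict menu, so $N\le M_{\mathcal V}(z)$.

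Mendelson and Vershynin (2003, Theorem 1) prove the following, with absolute constants $c_0,C_0$. For any probability measure and $0<r<1$, a class bounded by $1$ has $L_2$ covering number at most $(2/r)^{C_0N}$ at radius $r$, where $N$ is the largest size of a $c_0r$-shattered set.

Symmetrization and Dudley's entropy bound give
$$\Gamma_m=O\Big(\alpha+m^{-1/2}\int_\alpha^1\sqrt{\ln\mathcal N(r)}\,dr\Big),$$
where $\mathcal N$ bounds these covering numbers. Take $\alpha=\min(1,\epsilon/c_0)$ and substitute $z=c_0r$. ∎

## 3 The Multiple-Urns Problem with a Fixed Number of Samples

An agent has expected values $v\in[0,1]^m$ for $m$ urns that we can only sample. A selection rule is implementable if its expected allocation is the gradient of a convex function of $v$. With boundedly many samples, that function must be a polynomial.

Multivariate Bernstein polynomials need not preserve convexity. We therefore replace the logarithm in the usual soft maximum by a small power, whose extra curvature absorbs the error.

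Fix $\lambda\ge1$, $\eta\in(0,1/10]$, an integer $K\ge18\lambda^2/\eta$, and prices $p\in\mathbb R^m$. Let $\pi$ be the probability vector with $\pi_j\propto e^{-\lambda p_j}$. For $z\in[0,1]^m$ put
$$Z(z)=\sum_j\pi_je^{\lambda z_j},\qquad \sigma_j(z)=\frac{\pi_je^{\lambda z_j}}{Z(z)},\qquad\phi(z)=\frac{Z(z)^{\eta/\lambda}}{\eta}.$$

**The urn rule.** The input is $K$ bits for each urn, and $z_j$ denotes the mean of urn $j$'s bits. Let $g_j$ be $K$ times the increase in $\phi$ when the first bit of urn $j$ is changed from $0$ to $1$, with all other bits as given. Output
$$x_j=e^{-2\eta}g_j+\frac1m\Big(1-e^{-2\eta}\sum_lg_l\Big).$$

Write $\bar v=\frac1m\sum_jv_j$ and $\mu_j(v)=(1+v_j-\bar v)/2$.

**Theorem 3.1.** *For all input bits, $x$ is a probability vector and*
$$(1-3\eta)\sigma_j(z)\le x_j\le\sigma_j(z)+3\eta/m. \tag{2}$$
*There is a convex function $\Psi$ on $[0,1]^m$ such that $\mathbb E x=\nabla\Psi(v)$ whenever the bits are independent and those of urn $j$ have mean $\mu_j(v)$.*

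*Proof.* Differentiating gives
$$\partial_j\phi=d_j:=Z^{\eta/\lambda}\sigma_j,\qquad\partial_j\partial_l\phi=\lambda d_j\mathbf 1[j=l]-(\lambda-\eta)d_j\sigma_l.$$
Here $1\le Z^{\eta/\lambda}\le e^\eta$. Moving $z$ by $h$ in the supremum norm multiplies each $\sigma_j$ and $d_j$ by a factor between $e^{-2\lambda h}$ and $e^{2\lambda h}$.

The number $g_j$ is an average of $d_j$ over points within $1/K$ of $z$. Hence $e^{-3\eta}\sigma_j\le e^{-2\eta}g_j\le\sigma_j$, which proves the first claim.

Let $P(\mu)=\mathbb E\phi(z)$ for independent bits with means $\mu_j$. Differentiating in the mean of one bit gives the expected finite difference in that bit. By symmetry, $\partial_jP=\mathbb Eg_j$. Likewise $\nabla^2P=\mathbb EH$, where:

- for $j\ne l$, $H_{jl}$ is $K^2$ times the second difference of $\phi$ in one bit of each of the two urns;
- $H_{jj}$ is $K(K-1)$ times the second difference in two bits of urn $j$.

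Thus $H_{jl}$ is an average of $\partial_j\partial_l\phi$ over points within $2/K$ of $z$, multiplied by $1-1/K$ when $j=l$. Each of its two terms has relative error at most $9\lambda/K$ compared with its value at $z$.

For every $y\in\mathbb R^m$, Jensen's inequality gives $\sum_{j,l}d_j\sigma_l|y_j||y_l|\le\sum_jd_jy_j^2$. Therefore
$$y^\top Hy\ge\Big(\lambda-(\lambda-\eta)-\frac{18\lambda^2}{K}\Big)\sum_jd_jy_j^2\ge0.$$
So $P$ is convex, and so is $\Psi(v)=2e^{-2\eta}P(\mu(v))+\bar v$. The chain rule gives $\nabla\Psi(v)=\mathbb Ex$. ∎

## 4 A Bayesian Incentive Compatible Reduction

We prove a statement that applies to every prior.

**Theorem 4.1.** *For every $m\ge2$ there is an exactly BIC, interim individually rational reduction that gives each agent $i$ expected value at least $\mathrm{val}_i(\mathcal A)-\Gamma_m(F_i)-\epsilon$. It samples $O(m/\epsilon^2)$ profiles, makes $O(m\epsilon^{-4}\log^3(m/\epsilon))$ calls, and runs in expected time $\mathrm{poly}(n,m,1/\epsilon)$.*

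### 4.1 Surrogate Selection

Set
$$\eta=\frac{\epsilon}{21},\qquad\lambda=\frac{\ln m}{\eta},\qquad R=\Big\lceil\frac{2m}{\eta^2}\Big\rceil,\qquad K=\Big\lceil\frac{8\lambda^2}{\eta^2}\ln\frac{2Rm^2}{\eta}\Big\rceil.$$

**Shared data.** Sample $m$ profiles, which give *surrogates* $s_i^1,\dots,s_i^m$ for each agent $i$. A *trial* draws independent uniform indices $j_1,\dots,j_n\in[m]$ and calls $\mathcal A(s_1^{j_1},\dots,s_n^{j_n})$. Run a first batch of $8mK$ trials and a second batch of $2mK$ trials.

Fix an agent $i$. Her *urn* $\mathcal D_j$ is the law of a trial's outcome given the surrogates and $j_i=j$. She is *active* if every $j$ occurs as her index at least $2K+1$ times in the first batch. By a Chernoff bound, this fails with probability at most $me^{-K}\le\eta$.

For an active agent, let $o_{j,0},\dots,o_{j,2K}$ be the earliest first-batch outcomes with index $j$. Label the second-batch outcomes $o'_{j,\ell}$, for $j\in[m]$ and $\ell\in[2K]$, in a fixed order. Given the surrogates and her first-batch indices, all these outcomes are independent, with $o_{j,\ell}\sim\mathcal D_j$ and $o'_{j,\ell}\sim\frac1m\sum_l\mathcal D_l$.

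**A market of replicas.** A *market* consists of types $r_1,\dots,r_R$, called replicas, and bits $b_{a,j,\ell}$ for $a\in[R]$, $j\in[m]$, $\ell\in[2K]$. The bits are drawn independently with means
$$\frac{1+v(r_a,o_{j,\ell})-v(r_a,o'_{j,\ell})}2.$$

A *split* marks one index of each pair $\{2h-1,2h\}$, $h\in[K]$, for training and the other for testing. A random split uses $K$ fair coins. Let $z_a,z_a'\in[0,1]^m$ be replica $a$'s training and testing means. Starting from $p_1=0$, define
$$y_{a,j}=\frac{e^{\lambda(z_{a,j}-p_{a,j})}}{\sum_le^{\lambda(z_{a,l}-p_{a,l})}},\qquad p_{a+1,j}=p_{a,j}+\eta\Big(y_{a,j}-\frac1m\Big).$$
Let $x_a$ be the output of the urn rule on replica $a$'s testing bits, with prices $p_a$. The *load* of urn $j$ is
$$\Lambda_j=\mathbb E_{\rm split}\ \frac1R\sum_ax_{a,j}.$$

**Selection.** An inactive agent receives a uniform index $J_i$. An active agent takes one of two branches.

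1. *With probability $1-8\eta$:* put her report at a uniform position $a^*$ in a market whose other replicas are sampled from $F_i$. Draw a split, and then draw $J_i\sim x_{a^*}$.
2. *With probability $8\eta$:* build a market whose replicas are all sampled from $F_i$. Draw $J_i$ from $\rho_j=\big(1/m-(1-8\eta)\Lambda_j\big)/(8\eta)$.

The mechanism outputs a fresh call $\mathcal A(s_1^{J_1},\dots,s_n^{J_n})$. In total it samples $m+R$ profiles and makes $10mK+1$ calls.

### 4.2 Stationarity

Averaging over the split makes the load bound hold for all data, however unrepresentative. This is what lets all replicas and all agents share one set of calls.

**Lemma 4.2.** *In every market, $\Lambda_j\le(1+7\eta)/m$. Consequently $\rho$ is a distribution. It can be sampled exactly in expected polynomial time with no further calls or samples.*

*Proof.* The prices sum to zero. If $p_{a,j}\ge1$, Jensen's inequality gives $y_{a,j}\le1/\sum_le^{-\lambda p_{a,l}}\le1/m$, so that price does not rise. All prices are therefore at most $2$, and
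$$\frac1R\sum_ay_{a,j}=\frac1m+\frac{p_{R+1,j}}{\eta R}\le\frac{1+\eta}m.$$

Call a split *balanced* if $\|z_a-z_a'\|_\infty\le\eta/(2\lambda)$ for all $a$. For fixed bits, each coordinate of $z_a-z_a'$ is an average of $K$ independently signed terms of size at most $1$. By Hoeffding's inequality, a split is unbalanced with probability at most $2Rm\,e^{-K\eta^2/(8\lambda^2)}\le\eta/m$. On a balanced split, (2) gives
$$(1-4\eta)y_{a,j}\le x_{a,j}\le e^\eta y_{a,j}+3\eta/m. \tag{3}$$
Hence $m\Lambda_j\le e^\eta(1+\eta)+4\eta\le1+7\eta$.

Put $C'=(1-8\eta)m>1$, so that $C'\Lambda_j\le1-\eta$. We can flip a $\Lambda_j$-coin by drawing a split, a uniform $a$, and an index from $x_a$, and testing whether that index is $j$. Under the promise $C'\Lambda_j\le1-\eta$, the factory of Huber (2016, Theorem 1) produces an exact $C'\Lambda_j$-coin from at most $9.5C'/\eta$ expected flips.

Propose a uniform $j$, accept it with probability $1-C'\Lambda_j$, and repeat until acceptance. Each round succeeds with probability $8\eta$, and the result has law $\rho$. ∎

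**Lemma 4.3.** *Given the shared data, the indices of truthful agents are independent and uniform.*

*Proof.* Consider a truthful active agent. In both branches the replicas are independent draws from $F_i$, and in the first branch $a^*$ is independent of the market. Averaging over markets,
$$\Pr[J_i=j]=(1-8\eta)\mathbb E\Lambda_j+8\eta\,\mathbb E\rho_j=1/m.$$
Apart from the shared data, different agents use independent randomness. ∎

Suppose the other agents are truthful. Given the shared data and all of agent $i$'s own randomness, the final outcome then has law $\mathcal D_{J_i}$, whatever she reports.

### 4.3 Incentives and Implicit Payments

We use the implicit payments of Archer et al. (2004), in the multi-parameter form described by Dughmi et al. Only active agents in the first branch pay.

For report $t'$, draw $\alpha$ uniformly from $[0,1]$. Redraw her testing bits using the valuation $\alpha v(t',\cdot)$, and draw $J'$ from the urn rule at prices $p_{a^*}$. Charge $v(t',o_{J_i,0})-v(t',o_{J',0})$.

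**Lemma 4.4.** *The mechanism is BIC and interim individually rational, and expected payments are nonnegative.*

*Proof.* The report matters only for an active agent in the first branch. Condition on the surrogates, her first-batch indices, $a^*$, the split, and the training bits of the replicas before $a^*$. None of these depends on her report, and together they determine $p_{a^*}$.

Let $v_j=t\cdot\mathcal D_j$ be her true values and $v_j'=t'\cdot\mathcal D_j$ her reported ones. Under the conditioning, her testing bits are independent with means $\mu_j(v')$. By Theorem 3.1 her expected allocation is $\nabla\Psi(v')$, where $\Psi$ does not depend on the report. Her expected payment is
$$v'\cdot\nabla\Psi(v')-\int_0^1v'\cdot\nabla\Psi(\alpha v')\,d\alpha=v'\cdot\nabla\Psi(v')-\Psi(v')+\Psi(0)\ge0.$$
Her utility is therefore
$$\Psi(v')+(v-v')\cdot\nabla\Psi(v')-\Psi(0)\le\Psi(v)-\Psi(0),$$
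with equality when she is truthful. The right side is nonnegative because $\nabla\Psi\ge0$. ∎

### 4.4 Welfare Loss

*Proof of Theorem 4.1.* Only the welfare bound remains. Condition on agent $i$ being active and in the first branch, an event independent of the surrogates. Her expected value is $\mathbb E\frac1R\sum_ax_a\cdot v_a$, where $v_{a,j}=r_a\cdot\mathcal D_j$.

*Step I: replicas nearly maximize utility.* By (3) and the bound on unbalanced splits, $\mathbb E\,x_a\cdot v_a\ge\mathbb E\,y_a\cdot v_a-5\eta$.

Exponential weights lose at most $(\ln m)/\lambda=\eta$, so $y_a\cdot(z_a-p_a)\ge\max_j(z_{a,j}-p_{a,j})-\eta$. Also $\mathbb E\|z_a-\mu(v_a)\|_\infty\le\sqrt{\ln(2m)/(2K)}\le\eta$. Replace $z_a$ by $\mu(v_a)$, double, and cancel the common constant $1-\bar v_a$. This gives
$$\mathbb E\,y_a\cdot v_a\ge\mathbb E\max_j(v_{a,j}-2p_{a,j})+2\,\mathbb E\,y_a\cdot p_a-6\eta.$$

*Step II: utility is at least the algorithm's value, up to $\Gamma_m$.* The function $u(t)=\max_j(t\cdot\mathcal D_j-2p_{a,j})$ is a shifted indirect utility, and it is independent of $r_a$. Hence
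$$\mathbb E\,u(r_a)\ge\mathbb E\frac1m\sum_ju(s_i^j)-\Gamma_m(F_i)\ge\mathbb E\frac1m\sum_js_i^j\cdot\mathcal D_j-\Gamma_m(F_i).$$
The second inequality uses $\sum_jp_{a,j}=0$. The last expectation equals $\mathrm{val}_i(\mathcal A)$, since the input of a trial is distributed according to the prior.

*Step III: the price terms telescope.* We have $\|p_{a+1}\|_2^2\le\|p_a\|_2^2+2\eta\,y_a\cdot p_a+\eta^2$. Summing gives $\frac2R\sum_ay_a\cdot p_a\ge-\eta$.

The three steps give value at least $\mathrm{val}_i(\mathcal A)-\Gamma_m(F_i)-12\eta$. The conditioning event fails with probability at most $9\eta$, and $21\eta=\epsilon$. ∎

*Proof of Theorem 1.1.* Apply Theorem 4.1 and Lemma 2.2 with $m=1+\lceil M\epsilon^{-2}\ln(2/\epsilon)\rceil$. ∎

If $M_{\mathcal V}(z)=O(z^{-a})$ with $a\ge2$, the integral in Lemma 2.2 is $\tilde O(\epsilon^{1-a/2})$. Then $m=\tilde O(\epsilon^{-a})$ suffices and the cost is $\tilde O(\epsilon^{-a-4})$. With Proposition 2.1, this gives the upper bounds in the table.

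## 5 Lower Bounds for Black-Box Reductions

### 5.1 The Model and a Basic Inequality

Let $\mathcal V$ be a class of valuations on $\mathcal O$. An *environment over $\mathcal V$* has outcomes in $\mathcal O^n$, and agent $i$ evaluates coordinate $i$ by a valuation from $\mathcal V$. Feasibility is unknown, so a reduction must output an outcome returned by one of its calls, as in Gergatsouli et al. for general constraints. It may call $\mathcal A$ adaptively on any inputs. We only require the *average* loss per agent to be small.

A type determines a valuation but may carry more information. Our bounds for sample access use this: a type there is a valuation together with a payoff-irrelevant *tag*. Our bounds for known priors use no tags.

All hard instances have one form. Each agent's prior is uniform on a finite set $W$. There are lotteries $a_w$ on $\mathcal O$ and a map $f:W\to W$. On input $s$, the algorithm draws coordinate $i$ independently from $a_{s_i}$. If $s_i\notin W$, it uses the average of the $a_w$. The intention is that type $f(w)$ envies $a_w$.

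**Lemma 5.1.** *Let $c_w\in[0,1]$ and $L,B>0$, and put $\psi_w=Lw+c_w(w-f(w))$. Suppose that:*

*(H1) every implementable rule $x$ on $W$ satisfies $\frac1{|W|}\sum_wc_w(w-f(w))\cdot(x(w)-a_w)\ge\kappa$;*

*(H2) $\psi_w\cdot(a_{w'}-a_w)\le B\,\mathbf 1[f(w')=w]$ for all $w'\ne w$.*

*Consider a BIC reduction with loss at most $\epsilon_0$ and at most $q$ expected calls. Let $\beta$ be the probability, averaged over agents $i$, that some call has as its $i$th input a type $w'\ne t_i$ with $f(w')=t_i$. Then*
$$\kappa\le L\epsilon_0+B\Big(\beta+\frac1{|W|}\Big)+(L+2)\sqrt{\frac{\ln q}{2n}}.$$
*The last term can be dropped if every $a_w$ is deterministic.*

*Proof.* Let $o$ be the final outcome and put $S=\frac1n\sum_i\psi_{t_i}\cdot(o_i-a_{t_i})$. Applying (H1) to each agent's interim rule gives $\mathbb ES\ge\kappa-L\epsilon_0$.

Suppose call $k$ draws $o_i^k$ from the lottery $a_i^k$. By (H2), $\psi_{t_i}\cdot(a_i^k-a_{t_i})$ is at most $B$ times the indicator of the event defining $\beta$, plus $B|f^{-1}(t_i)|/|W|$. This bound does not depend on $k$, and its average expectation is $B(\beta+1/|W|)$.

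It remains to control $Y_k=\sum_i\psi_{t_i}\cdot(o_i^k-a_i^k)$. Given the past, this is a sum of independent centered terms, each with range of length at most $L+2$. Hoeffding's lemma gives $\mathbb E\sum_ke^{hY_k}\le q\,e^{h^2n(L+2)^2/8}$ for $h>0$. By Jensen's inequality with the best $h$,
$$\mathbb E\max_kY_k\le(L+2)\sqrt{n\ln(q)/2}.$$
The outcome $o$ is one of the $o^k$, so the claim follows. For deterministic lotteries, $Y_k=0$. ∎

If $f$ is a permutation, summing incentive constraints gives $\sum_w(w-f(w))\cdot x(w)\ge0$. Thus (H1) holds with $c_w=1$ and
$$\kappa=\frac1{|W|}\sum_wf(w)\cdot(a_w-a_{f(w)}). \tag{4}$$

**Hiding partners.** Suppose $f$ pairs up the elements of $W$. Give each type of each agent an independent uniform tag in $[0,1]$, and treat inputs with a wrong tag as lying outside $W$. A tag that has been neither reported nor sampled is guessed with probability zero. Each sampled profile contains agent $i$'s partner with probability $1/|W|$. So a reduction of expected cost at most $q$ satisfies, on average over the tags,
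$$\beta\le q/|W|. \tag{5}$$

### 5.2 From Strict Menus to Envy

A strict menu is itself incentive compatible, so we must mix its options to obtain a hard algorithm. Put $\delta=\epsilon/2$ and $\gamma=\delta^3/8$.

By (1), the prices of an $\epsilon$-strict menu differ by at most $1$. Keep $M'\ge\epsilon M/3$ options whose prices differ by at most $\delta$. For distinct retained options,
$$G_{kl}:=t_k\cdot(x_k-x_l)\in[\delta,1].$$
We identify options with their types.

Let $W$ be a set of retained types on which $G_{kl}\ge g\ge\delta$ for all $k\ne l$. Divide $W$ into *followers* and *anchors*. An *edge* joins a follower $k$ to an anchor $l$ if $G_{kl}\le g+\gamma$. Suppose that, for each $w$, either $f(w)=w$ or $\{w,f(w)\}$ is an edge.

If $f(w)=w$, put $a_w=x_w$. Otherwise let $k$ be the follower and $l$ the anchor of the edge, and put
$$a_w=(1-b)x_l+bx_k,\qquad b=\begin{cases}b_1:=\delta^2/4&\text{if }w=k,\\ b_2:=\delta/2&\text{if }w=l.\end{cases}$$

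**Lemma 5.2.** *Let $w'\ne w$.*

*(i) If $f(w')\ne w$, then $w\cdot a_{w'}\le w\cdot a_w-\gamma$.*

*(ii) If $f(w')=w\ne f(w)$, then $w\cdot a_{w'}\ge w\cdot a_w+\gamma$.*

*Proof.* Call $w\cdot(x_w-a)$ the shortfall of a lottery $a$. The shortfall of $a_w$ is zero if $f(w)=w$. Otherwise it lies in $[(1-b_1)g,(1-b_1)g+\gamma]$ for a follower, and in $[\delta^2/2,\delta/2]$ for an anchor. Since $b_1g\ge2\gamma$, it is always at most $g-\gamma$.

In case (i), $a_{w'}$ mixes options other than $w$, so its shortfall is at least $g$.

In case (ii), if $w$ is a follower, the shortfall of $a_{w'}$ is at most $(1-b_2)g+\gamma\le(1-b_1)g-\gamma$. If $w$ is an anchor, it is at most $b_1\le\delta^2/2-\gamma$. ∎

By (i), (H2) holds for any weights $c_w$, with $L=2/\gamma$ and $B=L+2\le4/\gamma$. For $\epsilon_0\ge0$, Lemma 5.1 becomes
$$\frac{\kappa\gamma}4\le\epsilon_0+\beta+\frac1{|W|}+\sqrt{\frac{\ln q}{2n}}. \tag{6}$$
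In proving Theorem 1.2 we may assume $1\le q\le M$. We may also assume $M'\ge2$, since otherwise both bounds are trivial.

### 5.3 Sample Access to the Prior

*Proof of Theorem 1.2(a).* Repeatedly remove the ordered pair $(k,l)$ of remaining types with the smallest $G_{kl}$. The removed values are nondecreasing. Some consecutive run of at least $\lfloor M'/2\rfloor/\lceil1/\gamma\rceil$ pairs therefore has values within $\gamma$ of its first value $g$.

Let $W$ be the types in this run, so $|W|=\Omega(\epsilon^4M)$. They were all present when the run began, so $G_{kl}\ge g$ throughout $W$. In each pair $(k,l)$, make $k$ the follower and $l$ the anchor, and let $f$ exchange them. By (4) and Lemma 5.2(ii), we can take $\kappa=\gamma$.

Choose $n=\lceil128\gamma^{-4}\ln2M\rceil$ and $\epsilon_0=\gamma^2/16$. Averaging (6) over the tags and using (5) gives $(q+1)/|W|\ge\gamma^2/8$. Hence $q=\Omega(\epsilon^{10}M)$. ∎

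### 5.4 Known Priors

With a known prior, a partner is easy to find. We instead give each type many potential neighbors and arrange the envy along long paths.

*Proof of Theorem 1.2(b).* Put $H=\lceil1/\gamma\rceil$, $D=\lceil M'^{1/H}\rceil-1$ and $T=1+\lceil3/\gamma\rceil$.

*Step I: a graph of large degree.* Start with all retained types and $g=\delta$. Join $k$ and $l$ if $\min(G_{kl},G_{lk})\le g+\gamma$. If no subgraph has minimum degree at least $D$, the graph is $D$-colorable. In that case keep a largest color class, increase $g$ by $\gamma$, and repeat. This preserves the condition $G_{kl}\ge g$.

After $H$ rounds we would have $g>1$ and at least $M'/D^H>1$ types, which is impossible. So some round finds a subgraph of minimum degree at least $D$.

A random division into followers and anchors turns each joined pair into an edge with probability at least $1/4$. For some division, repeatedly deleting vertices of small degree leaves a nonempty bipartite graph of edges with minimum degree at least $D/8$.

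*Step II: nearly perfect matchings.* We follow an argument of Pyber (1985). Let $X$ be the larger side. Replace $X$ by a minimal nonempty subset with at most as many neighbors as members. By minimality and Hall's theorem, $X$ has a perfect matching with its neighborhood. Delete that matching and repeat inside $X$. This yields $\lceil D/8\rceil$ edge-disjoint matchings with nested, nonempty vertex sets.

Cut this list into $\lceil4T\ln M\rceil+1$ blocks of $N$ consecutive matchings, with $N$ as large as possible. We may assume that $N$ exceeds a large constant times $\gamma^{-3}$, since otherwise the claimed bound is below $1$.

The vertex sets cannot shrink by a factor $1-1/(4T)$ in every block. So in some block, every matching covers at least that fraction of the vertex set $W$ of the block's first matching. The uniform distribution on $W$ is the known prior.

Independently for each $w$, choose one of these $N$ matchings uniformly. Let $f(w)$ be the partner of $w$ in it, or $w$ itself if it is unmatched. The matrix $Q(w,w')=\Pr[f(w)=w']$ is symmetric and stochastic. Its off-diagonal entries are at most $1/N$, and its average diagonal entry is at most $1/(4T)$.

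*Step III: many paths.* A *path* is a sequence of distinct types $w_0,\dots,w_T$ with $w_{h+1}=f(w_h)$. From a uniform start, the iterates of $f$ follow the stationary chain $Q$ until their first repetition. They therefore form a path with probability at least $1-1/4-T^2/N\ge1/2$.

Let $Z_w$ count the paths that end at $w$, so $\mathbb E\sum_wZ_w\ge|W|/2$. Two paths with the same endpoint first meet at a common position $h$ and agree from then on. Given one path, the expected number of paths that first meet it at position $h$ is at most a column sum of $Q^h$, which is $1$. Hence
$$\mathbb E\sum_wZ_w^2\le(T+1)\,\mathbb E\sum_wZ_w.$$
By Cauchy–Schwarz, the expected number of distinct endpoints is at least $|W|/(2T+2)$.

Choose one path for each endpoint. The chosen paths have distinct types at each fixed position. Let $c_w$ be $1/T$ times the number of their visits to $w$ at positions $0,\dots,T-1$. Then $c_w\le1$.

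*Step IV: incentives along a path.* Let $x$ be implementable with utilities $U$. Its incentive constraints give
$$\sum_{h<T}(w_h-w_{h+1})\cdot x(w_h)\ge U(w_0)-U(w_T)\ge-1.$$
Regrouping terms and applying Lemma 5.2(ii) at $w_1,\dots,w_{T-1}$ gives
$$\sum_{h<T}(w_{h+1}-w_h)\cdot a_{w_h}\ge(T-1)\gamma-1\ge2.$$
So (H1) holds with $\kappa$ equal to the number of chosen paths divided by $T|W|$. Thus $\mathbb E_f\,\kappa=\Omega(\gamma^2)$.

Finally, let each call reveal $f$ at all $n$ of its inputs. A newly revealed value $f(w')$, with $w'\ne t_i$, equals $t_i$ with probability at most $1/N$. So $\mathbb E_f\,\beta\le nq/N$. Averaging (6) over $f$ and using $|W|\ge N$,
$$\Omega(\gamma^3)\le\epsilon_0+\frac{nq+1}N+\sqrt{\frac{\ln q}{2n}}.$$

Take $\epsilon_0$ to be a small constant times $\gamma^3$, and $n$ a large constant times $\gamma^{-6}\ln2M$. Then
$$q=\Omega(\gamma^3N/n)=\Omega\big(\epsilon^{O(1)}M^{1/H}/\ln^22M\big).$$
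The theorem follows because $\ln^22M=O(H^2M^{1/(2H)})$. ∎

**Corollary 5.3.** *Let $\mathcal V_1,\mathcal V_2,\dots$ be valuation classes.*

*(a) With sample access, a BIC reduction with loss $\epsilon$ and expected time $\mathrm{poly}(n,k,1/\epsilon)$ exists over $\mathcal V_k$ if and only if $M_{\mathcal V_k}(\epsilon)\le\mathrm{poly}(k,1/\epsilon)$.*

*(b) With known priors, $\mathrm{poly}(n,k)$ calls suffice for every fixed $\epsilon$ if and only if $M_{\mathcal V_k}(\epsilon)\le\mathrm{poly}(k)$ for every fixed $\epsilon$.*

*Proof.* Theorem 1.1 gives sufficiency. In Theorem 1.2 the number of agents is logarithmic in $M$, so a polynomial dependence on $n$ cannot absorb a power of $M$. This gives necessity. ∎

### 5.5 The Exponent of the Dimension

For the first two classes in the table, direct constructions avoid the polynomial change in accuracy. Both use one agent and deterministic lotteries $a_w$.

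**Proposition 5.4.**

*(a) For each integer $\Delta\ge1$ and each $\epsilon$, some class of doubling dimension $\Delta$ requires $\Omega(\epsilon^{-\Delta})$ calls for loss $\epsilon/4$, even with a known prior.*

*(b) Some class that is affine and $1$-Lipschitz on the unit ball of $\mathbb R^d$ requires cost at least $\frac13(32\sqrt\epsilon)^{-d}-1$ for loss $\epsilon\le1/16$, with sample access.*

*Proof.* In both parts we use Lemma 5.1 with $L=c_w=1$, so $\psi_w=2w-f(w)$.

(a) Let $W$ be the words of length $\lfloor\log_2(1/\epsilon)\rfloor+1$ over $2^\Delta$ letters. Words that first differ at position $j$ are at distance $2^{1-j}\ge\epsilon$. Outcomes are the $1$-Lipschitz functions $o:W\to[0,1]$, and $v(w,o)=o(w)$. This class has doubling dimension $\Delta$, and $|W|\ge\epsilon^{-\Delta}$.

Let $f$ be a uniformly random cyclic permutation. Let $a_w$ equal $\epsilon/2$ at $w$, $\epsilon$ at $f(w)$, and $0$ elsewhere. Then $\psi_w\cdot a_w=0$, (H2) holds with $B=2\epsilon$, and (4) gives $\kappa=\epsilon/2$. So $\beta+1/|W|\ge1/8$.

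After $h$ values of $f$ are known, a new one equals the agent's type with probability at most $1/(|W|-h-1)$. If $32q<|W|$, Markov's inequality gives
$$\mathbb E_f\,\beta\le\frac1{32}+\frac{32q}{|W|-32q}.$$
Hence $q=\Omega(|W|)$.

(b) For $\theta,o$ in the unit ball, let $v(\theta,o)=\frac12+\frac18(|\theta|^2-|\theta-o|^2)$. This is affine in $\theta$. Put $h=2\sqrt\epsilon$ and fix a unit vector $e$.

Choose at least $(16h)^{-d}$ centers $z$ in the ball of radius $1/2$, at pairwise distance at least $8h$. Let $W$ consist of the points $z\pm he$. Let $f$ exchange the two points of each center, and let $a_w$ be the outcome located at $f(w)$. By (4), $\kappa=h^2/2$.

The function $\psi_w$ is given by the formula for $v$ at the point $2w-f(w)$. That point is at distance $4h$ from $a_w$, at distance $2h$ from $a_{f(w)}$, and at distance at least $4h$ from every other $a_{w'}$. So (H2) holds with $B=3h^2/2$. Since $\epsilon=h^2/4$, Lemma 5.1 and (5) give $(q+1)/|W|\ge1/6$. ∎

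## 6 Summary and Future Directions

The size of strict menus determines the cost of exactly BIC reductions from samples, up to factors polynomial in $1/\epsilon$ and a polynomial change in accuracy. The exponential dependence on the doubling dimension is necessary for some classes. For convex valuations the exponent is half the number of parameters, up to an additive constant, and some classes of infinite doubling dimension have fully polynomial reductions.

Three gaps remain.

- With known priors, the exponent of $M$ in our lower bound decreases with $\epsilon$. Corollary 5.3(b) is therefore a statement about each fixed accuracy. We do not know whether the exponent can be an absolute constant.
- The general converse in Theorem 1.2(a) compares margin $\epsilon$ with loss of order $\epsilon^6$. A finer parameter might capture the loss up to a constant factor.
- In the first two rows of the table, the upper and lower bounds differ by a factor $\tilde O(\epsilon^{-4})$.
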